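\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\title[Two-torsion in the homology cobordism group]{Two-torsion in the homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HFL}{\widehat{\mathit{HFL}}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\uuu}{\mathfrak{u}}
\newcommand{\vvv}{\mathfrak{v}}
\newcommand{\www}{\mathfrak{w}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lk}{lk}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
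\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We construct integer homology spheres that are diffeomorphic to their mirrors but bound no
rational homology ball. It follows that the three-dimensional homology cobordism group has
torsion. In fact it contains $(\ZZ/2)^\infty$.

The obstruction is a correction term in Heegaard Floer homology with coefficients in
$\ZZ_{(2)}$. We bound it by turning a Floer homology class into a solution of a system of linear
equations, which is designed to have no solution over that ring.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The homology cobordism group $\Theta^3_\ZZ$ consists of oriented integer homology 3--spheres up to
smooth homology cobordism. Furuta~\cite{Fu} and Fintushel and Stern~\cite{FS} showed that it
contains $\ZZ^\infty$. Fr{\o}yshov~\cite{Fr} found a $\ZZ$ summand, and Dai, Hom, Stoffregen, and
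Truong~\cite{DHST} found a $\ZZ^\infty$ summand.

Much less is known about torsion. Manolescu~\cite{Ma1} disproved the triangulation conjecture by
showing that no element of order two has Rokhlin invariant one. Whether $\Theta^3_\ZZ$ has any
torsion is a long-standing question; see the surveys~\cite{Ma2,Sa}.

Candidates are easy to find. If $Y\cong -Y$, then $Y\# Y$ bounds a homology ball. The difficulty is
to show that $Y$ does not, since every homomorphism to a torsion-free group vanishes on $Y$. Boyle
and Chen~\cite{BC} proposed branched double covers of amphichiral knots as examples. Hendricks,
Stoffregen, and Zemke~\cite{HSZ} examined symmetric splices and found that, for a large class of
them, the involutive Floer invariants are trivial. For knots, Hedden, Kim, and
Livingston~\cite{HKL} detected two-torsion by using several $\Spinc$ structures on a branched
cover, but a homology sphere has only one.

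Our starting point is the duality between a manifold and its mirror. In~\cite{Za}, Zarev shows
that mirror bordered sutured manifolds have dual invariants, and uses this to write down a canonical
diagonal class in the Floer homology of a double. This raises a question. Does every manifold that
is diffeomorphic to its mirror carry a distinguished class of a similar kind? Over a field there
is a weak substitute. Duality forces the correction term of~\cite{OS:graded} to vanish, so
$\HF^-(Y)$ has a class of degree zero that generates $\HF^\infty(Y)$. The argument gives no formula
for this class. In this paper we show that over the integers it need not exist.

\subsection{Results}
\label{sec:intro_results}

Let $R=\ZZ_{(2)}$ be the ring of rational numbers with odd denominator. We grade $\HF^-$ so that
the generator of $\HF^-(S^3)$ has degree zero.

\begin{defn}
\label{def:dR}
Let $Y$ be a rational homology sphere with a $\Spinc$ structure $\ttt$. Then $d_R(Y,\ttt)$ is the
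largest degree of a homogeneous class in $\HF^-(Y,\ttt;R)$ whose image generates
$\HF^\infty(Y,\ttt;R)\cong R[U,U^{-1}]$ as a module over $R[U,U^{-1}]$.
\end{defn}

Like the usual correction term, $d_R$ is an invariant of $\Spinc$ rational homology cobordism.
Unlike it, $d_R$ need not change sign when the orientation is reversed.

\begin{THM}
\label{thm:main}
For every $k\geq0$ there is an integer homology sphere $Y$ that has an orientation-reversing
diffeomorphism of order four and satisfies $d_R(Y)<-k$. In particular $Y\#Y$ bounds an integer
homology ball, while $Y$ bounds no rational homology ball.
\end{THM}

\begin{THM}
\label{thm:torsion}
The group $\Theta^3_\ZZ$ contains a subgroup isomorphic to $(\ZZ/2)^\infty$. The subgroup can be
chosen to inject into the rational homology cobordism group.
\end{THM}

The manifolds are constructed as follows. Let $\sigma$ be a rotary reflection of $S^3$ of order
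four. We do surgery on a link $L_0\cup L_1\cup L_2\cup L_3$ whose parts are permuted cyclically by
$\sigma$. The linking form is negative definite on the even parts and positive definite on the odd
parts. Think of a game in which a player $A$ chooses a $\Spinc$ structure on the even handles, a
player $B$ chooses one on the odd handles, and $A$ receives $c_1^2/4$.

We insert many twists into the link. After that, a class as in Definition~\ref{def:dR} answers
each move of $B$ with a formal $R$--linear combination of moves of $A$. The twists are arranged
so that the $L_0$ part of the answer cannot depend on the $L_1$ part of the move, and the $L_2$
part cannot depend on the $L_3$ part. These are linear conditions on the coefficients. We choose
the linking numbers so that $A$ faces two alternatives. In one of them the conditions have no
solution modulo $2$, and in the other they have no solution over $\QQ$. So there is no solution
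over $R$. This produces a rational homology sphere, and two more symmetric surgeries remove its
homology.

The conditions on $A$ are the no-signalling conditions of quantum information theory, and the
modulo $2$ obstruction is modeled on the Popescu--Rohrlich box~\cite{PR}. That min-max values over
$\ZZ$ can fail to be self-dual is known in Morse theory, through an example of Laudenbach;
see~\cite{We}.

\subsection{Further implications and speculations}
\label{sec:speculations}

Theorem~\ref{thm:torsion} shows that $\Theta^3_\ZZ$ is not free and has no invariant total order.
The correction terms of our examples vanish over every field. So Heegaard Floer homology with
integer coefficients obstructs homology cobordisms that none of these correction terms obstruct.

The order of the symmetry matters in our construction. With an involution the two players would
simply be exchanged, and $A$ could copy the move of $B$. This is a solution over $\ZZ$, and it plays
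the role that the diagonal class plays in~\cite{Za}.

Our surgery diagrams are very large, and it would be interesting to find a small example. We do
not know whether $\Theta^3_\ZZ$ has elements of finite order greater than two.

\subsection*{Organization}
Section~\ref{sec:topology} introduces symmetric links and the twisting operations.
Section~\ref{sec:floer} recalls what we need from Heegaard Floer theory and describes the Floer
homology of highly twisted surgeries in high degrees. Section~\ref{sec:game} constructs the game,
and is elementary. In Section~\ref{sec:strategies} we extract a strategy from a Floer homology
class. Section~\ref{sec:spheres} passes to integer homology spheres and proves
Theorems~\ref{thm:main} and~\ref{thm:torsion}. Appendix~\ref{sec:lattices} contains a lemma on
lattices.

\section{Topological preliminaries}
\label{sec:topology}

All manifolds are smooth, compact, and oriented. Let $L$ be an oriented framed link in a rational
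homology sphere $N$, and let $N_L$ be the result of surgery. Linking numbers and framings define a
rational symmetric form $Q$ on the free abelian group $\Lambda$ generated by the components. This is
the intersection form of the trace of the surgery. If it is nondegenerate, then
\begin{equation}
\label{eq:order}
|H_1(N_L)|=|H_1(N)|\cdot|\det Q|.
\end{equation}

\subsection{Symmetric manifolds and links}
\label{sec:symmetric}

Define $\sigma\colon S^3\to S^3$ by $\sigma(z,w)=(iz,\bar w)$, where $S^3\subset\CC^2$. It reverses
orientation and has order four. It generates a free action away from the \emph{axis} $\{z=0\}$,
and $\sigma^2$ is the rotation by $\pi$ about the axis. The following definition is recursive, and
starts with $(S^3,\sigma)$.

\begin{defn}
\label{def:symmetric}
A \emph{symmetric link} in a symmetric manifold $(N,\sigma)$ is an oriented framed link
$L=L_0\sqcup L_1\sqcup L_2\sqcup L_3$, disjoint from the axis, with $L_j=\sigma^j(L_0)$ as framed
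links. If its linking form is nondegenerate, then $N_L$, with the induced action of $\sigma$, is
again a \emph{symmetric manifold}.
\end{defn}

We call $L_j$ the \emph{sectors} of $L$, and read $j$ modulo $4$. Accordingly
$\Lambda=\bigoplus\Lambda_j$, and $\sigma$ acts on $\Lambda$ by shifting the summands. As $\sigma$
reverses orientation, the form $Q$ is \emph{anti-invariant}: $Q(\sigma u,\sigma v)=-Q(u,v)$. Put
\[
L_A=L_0\cup L_2,\qquad L_B=L_1\cup L_3,
\]
and define $\Lambda_A$ and $\Lambda_B$ in the same way.

We call $L$, or $Q$, \emph{polarized} if $Q$ is negative definite on $\Lambda_A$. Then $Q$ is
positive definite on $\Lambda_B$, and hence also on the orthogonal complement of $\Lambda_A$. So
$Q$ is nondegenerate, and undoing the surgery on $L_B$ gives a negative definite cobordism
\begin{equation}
\label{eq:V}
V\colon N_L\to N_{L_A}.
\end{equation}
It is the trace of $L_B\subset N_{L_A}$ with its orientation reversed.

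\begin{lem}
\label{lem:realization}
Let $(N,\sigma)$ be symmetric, and let $h_1,\dots,h_n\in H_1(N)$. Let $Q$ be an anti-invariant
rational symmetric form on $(\ZZ^n)^4$ that agrees modulo $\ZZ$ with the linking numbers of the
classes $\sigma^jh_i$. Then $Q$ is the linking form of a symmetric link whose sector $L_0$
represents $h_1,\dots,h_n$.
\end{lem}
\begin{proof}
A generic link $L_0$ in these classes misses the axis and its own images under $\sigma$,
$\sigma^2$, and $\sigma^3$. Its linking form differs from $Q$ by an anti-invariant integer form. A
crossing change between two components, repeated at the three images of the crossing, changes one
$\sigma$--orbit of linking numbers by $\pm1$. The only exception is a pair $K,\sigma^2K$, where the
change is $\pm2$. For such a pair we instead push $K$ across the axis, moving its images with it.
This changes $\lk(K,\sigma^2K)$ by $\pm1$. Both signs are available in each case. Finally, we
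adjust the framings.
\end{proof}

\subsection{Twisting}
\label{sec:twisting}

Let $T_g$ be the positive torus knot $T_{2,2g+1}$. Given a symmetric link $L$, let $L^g$ be the
symmetric link obtained by taking the connected sum of each component of $L_0$ with $T_g$. So the
even sectors acquire copies of $T_g$, and the odd sectors acquire copies of its mirror.

For a symmetric link in $S^3$ we need a second operation. For each pair of components
$K\subset L_0$ and $K'\subset L_1$, choose two small balls through which $K$ and $K'$ run side by
side. In the first ball they should run in the same direction, and in the second in opposite
directions. This can be arranged by an equivariant isotopy, with all the balls and their images
disjoint. Insert a twist region with $2g$ positive crossings in the first ball, and one with $2g$
negative crossings in the second. Extend by $\sigma$, and also tie in the torus knots as above. We
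denote the result by $L^{[g]}$.

Neither operation changes linking numbers or homology classes, and we keep the same framing
coefficients. We use this to identify $\Spinc$ structures for different values of $g$.

\section{Correction terms and surgery}
\label{sec:floer}

\subsection{Cobordism maps}
\label{sec:cobordisms}

Write $H(Y,\ttt)=\HF^-(Y,\ttt;R)$, and let $H(Y)$ be the sum over all $\ttt$. By a \emph{definite
cobordism} we mean a connected cobordism between rational homology spheres with $b_1=b_2^+=0$. We
use the following facts, which hold over $\ZZ$.
\begin{enumerate}
\item A definite cobordism $W$ with a $\Spinc$ structure $\sss$ induces a map $F_{W,\sss}$,
defined up to sign, of degree
\[
\deg\sss=\frac{c_1(\sss)^2+b_2(W)}{4}.
\]
These maps compose, up to sign, under gluing along rational homology spheres~\cite{OS:triangles}.
For the underlying naturality statements see~\cite{JTZ}, and~\cite{Ga,AM} for integer coefficients.
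\item The map that $(W,\sss)$ induces on $\HF^\infty$ is an
isomorphism~\cite[proof of Theorem~9.6]{OS:graded}.
\item If $\Sigma\subset W$ is an embedded sphere with $\Sigma^2<0$ and
$\langle c_1(\sss),\Sigma\rangle=-\Sigma^2$, then
$F_{W,\sss}=\pm F_{W,\sss+\PD[\Sigma]}$~\cite[Theorem~3.1]{OS:symplectic}.
\end{enumerate}

For each $(Y,\ttt)$, fix an isomorphism $\HF^\infty(Y,\ttt;\ZZ)\cong\ZZ[U,U^{-1}]$. Setting $U=1$
gives a map
\[
\tau\colon H(Y,\ttt)\to R,
\]
and $d_R(Y,\ttt)$ is the largest degree of a homogeneous class on which $\tau$ is a unit. This is
finite, since $\HF^-$ is bounded above and agrees with $\HF^\infty$ in low degrees.

By (2), we can fix the sign of each $F_{W,\sss}$ by requiring that
\begin{equation}
\label{eq:tau}
\tau\circ F_{W,\sss}=\tau.
\end{equation}
With this choice the composition law and the relation (3) hold with no signs.
Equation~\eqref{eq:tau} also shows that $d_R$ increases by at least $\deg\sss$ along $(W,\sss)$.
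Applying this to a rational homology cobordism and to its reverse gives the following.

\begin{prop}
\label{prop:invariance}
The number $d_R$ is an invariant of $\Spinc$ rational homology cobordism, and $d_R(S^3)=0$. \qed
\end{prop}

\subsection{Floer homology in high degrees}
\label{sec:high}

Let $\FF=\ZZ/2$. For a link $L\subset S^3$, let $\delta(L)$ be the maximum of $M-\sum A_i$ over the
support of the link Floer homology $\HFL(L;\FF)$ of~\cite{OS:links}. Here $M$ is the Maslov
grading and the $A_i$ are the Alexander gradings. The same definition applies to a knot in a
rational homology sphere. By the K\"unneth formula, $\delta(K\#T_g)=\delta(K)-g$.

\begin{lem}
\label{lem:delta}
Let $L\subset S^3$ be a symmetric link. If $L'$ is a sublink of $L^{[g]}$ with $n_j$ components in
sector $j$, then, as $g\to\infty$,
\[
\delta(L')=-g\sum_{j}(-1)^j\,n_j(1+n_{j+1})+O(1).
\]
\end{lem}
\begin{proof}
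We use the spanning tree model; see~\cite{OS:alternating} for knots and~\cite{BL} for links. Fix
a connected diagram. Up to a constant that depends only on the number of components, every value
of $M-\sum A_i$ on the support of $\HFL$ has the form
\[
-\tfrac12\sum_{c}\operatorname{sign}(c).
\]
The sum is over the crossings that receive the oriented resolution, in some resolution of the
diagram into a single circle.

Choose a connected diagram of $L'$ that shows the inserted twist regions and is otherwise
independent of $g$. A twist region between $L'$ and a deleted component disappears. In a
resolution into a single circle, at most one crossing of each twist region is resolved into a cap
and a cup, since two would enclose a separate circle. The remaining crossings are resolved along
the twist. That is the oriented resolution if the strands run in the same direction, and the
unoriented one if they do not.

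So a region with opposite directions contributes $O(1)$. A region with equal directions contributes
$-g+O(1)$ if its crossings are positive, and $g+O(1)$ if they are negative. There is one such
region for each component in sector $j$, and one for each pair of components in sectors $j$ and
$j+1$. Its crossings have sign $(-1)^j$.
\end{proof}

Let $W\colon Y_-\to Y_+$ be a definite cobordism made of 2--handles. Consider the map
\[
\Phi_W=\sum_{\uuu}F_{W,\uuu}\colon
\bigoplus_{\uuu\in\Spinc(W)}H(Y_-,\uuu|_{Y_-})\to H(Y_+).
\]
We shift each summand by $\deg\uuu$, so that $\Phi_W$ preserves degrees. The source is finitely
generated in each degree, since $W$ is negative definite. The map $\Phi_W$ splits according to the
restriction of $\uuu$ to $Y_+$.

\begin{prop}
\label{prop:high}
Fix a rational number $d$. In each of the following cases, $\Phi_W$ is an isomorphism in all
degrees $\geq d$ once $g$ is sufficiently large.
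\begin{enumerate}
\item[(a)] $W$ is the trace of $K\#T_g$, where $K$ is a fixed framed knot with negative
self-linking in a rational homology sphere.
\item[(b)] $J^g$ is a sequence of framed links in $S^3$, all with the same negative definite
linking matrix, and $S$ is a set of components. Every sublink $J'\subset J^g$ that meets $S$ has
$\delta(J')\to-\infty$. The cobordism $W$ is the trace of $S$, attached to the surgery on
$J^g\setminus S$.
\end{enumerate}
\end{prop}
\begin{proof}
It is enough to prove this over $\FF$, for every $d$. Indeed, $\Phi_W$ is induced by a map of
complexes of free $R$--modules that are finitely generated in each degree. If the homology of its
cone vanishes in some degree with $\FF$ coefficients, then it vanishes in that degree with $R$
coefficients, by the universal coefficient theorem and Nakayama's lemma.

For (b) we use the link surgery formula of Manolescu and Ozsv\'ath~\cite{MO}, together with their
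description of gradings and of cobordism maps. It says that $\CF^-(Y_+;\FF)$ is computed by a
complex with the following properties.
\begin{itemize}
\item It is made of complexes $A^-_{\mathbf s'}(J')$, one for each sublink $J'\subset J^g$ and each
$\mathbf s$ in an affine lattice. Here $\mathbf s'$ is an affine function of $\mathbf s$, and the
differential never enlarges $J'$.
\item The Maslov grading of this term is shifted by $\nu(\mathbf s)+|J'|$. Here $\nu$ is a quadratic
function that depends only on the linking matrix. In our case its leading term is negative
definite.
\item The terms with $J'\cap S=\varnothing$ form a subcomplex, and its inclusion induces $\Phi_W$.
\end{itemize}
The complex $A^-_{\mathbf s'}(J')$ has a model that is generated, over the ring of $U$ variables,
by a basis of $\HFL(J')$. A generator has Maslov grading
\begin{equation}
\label{eq:top}
M-2\sum_i\max(A_i-s_i',0)\ \leq\ \delta(J')+\sum_i s_i'.
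\end{equation}
The function $\nu(\mathbf s)+\sum s_i'$ is bounded above, independently of $g$. So the homology of
the quotient complex is supported in degrees at most $C+\max\delta(J')$, where $C$ is independent
of $g$ and $J'$ ranges over the sublinks that meet $S$. This bound tends to $-\infty$.

For (a) we use the mapping cone formula for a rationally null-homologous
knot~\cite[Theorem~6.1]{OS:rational}; see~\cite{HL} for its minus version and gradings. It
presents $\CF^-(Y_+;\FF)$ as the cone of a map from a product of complexes $A^-_s$ to a product of
complexes $\CF^-(Y_-,\uuu|_{Y_-};\FF)$. The inclusion of the latter induces $\Phi_W$. The grading
of $A_s^-$ is shifted by a quadratic function of $s$ that has negative leading term and is
independent of $g$. So \eqref{eq:top} applies again, now with $\delta(K\#T_g)=\delta(K)-g$.
\end{proof}

\section{The game}
\label{sec:game}

\subsection{Strategies}
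\label{sec:strategy_def}

Let $Q$ be a polarized anti-invariant integer form on $\Lambda=(\ZZ^n)^4$. We write a vector as
$\eps=(\eps_0,\eps_1,\eps_2,\eps_3)$, or as $(x,y)$ with $x=(\eps_0,\eps_2)$ and
$y=(\eps_1,\eps_3)$. Put $q(x,y)=\frac14Q(\eps,\eps)$. A vector is \emph{odd} if all of its
entries are odd, and is a \emph{sign vector} if all of its entries are $\pm1$.

\begin{defn}
\label{def:strategy}
A \emph{strategy of level $t$} for $Q$ assigns to each sign vector $y$ a finitely supported
function $a_y$ from odd vectors $x$ to $R$, with the following properties.
\begin{enumerate}
\item[(S1)] $\sum_xa_y(x)=1$.
\item[(S2)] $a_y(x)=0$ unless $q(x,y)\geq t$.
\item[(S3)] The marginal $\eps_0\mapsto\sum_{\eps_2}a_y(\eps_0,\eps_2)$ does not depend on
$\eps_1$. The marginal $\eps_2\mapsto\sum_{\eps_0}a_y(\eps_0,\eps_2)$ does not depend on $\eps_3$.
\end{enumerate}
\end{defn}

We refer to the values of $a_y$ as \emph{weights}. They may be negative. Let $D$ be the diagonal
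form that equals $(-1)^{j+1}I$ on $\Lambda_j$.

\begin{thm}
\label{thm:game}
For every $k\geq0$ there is a polarized anti-invariant integer form $Q$, with $Q\equiv D$ modulo
$8$, that has no strategy of level $-k$.
\end{thm}

We first describe a game on a graph, and then encode it by a quadratic form.

\subsection{A game on a graph}
\label{sec:graph}

Let $\Gamma_1=\RR/\ZZ$. Let $\Gamma_2$ be a wedge of two circles, each parametrized by $t\in[0,1]$,
with wedge point $*$. Put $\Gamma=\Gamma_1\sqcup\Gamma_2$.

Define $\widetilde Z\subset\Gamma_2\times\RR/2\ZZ$ to be the union of the graphs of the functions
\begin{align*}
t&\mapsto\tfrac25(i+t),\quad i=0,\dots,4, &&\text{over the first circle,}\\
t&\mapsto0\quad\text{and}\quad t\mapsto\tfrac25(1+t), &&\text{over the second circle.}
\end{align*}
No two points in the same fiber differ by $1$. So $\widetilde Z$ projects homeomorphically onto a
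subset $Z\subset\Gamma_2\times\Gamma_1$. Therefore $Z$ has an open neighborhood $\mathcal N$ on
which the projection to $\Gamma_1$ lifts to a continuous map
\[
\theta\colon\mathcal N\to\RR/2\ZZ .
\]

Choose a continuous symmetric function $p\colon\Gamma\times\Gamma\to\RR$ such that
\begin{itemize}
\item $p>1$ on $\Gamma_2\times\Gamma_2$ and on $Z$;
\item $p<-1$ on $\Gamma_1\times\Gamma_1$ and on $(\Gamma_2\times\Gamma_1)\setminus\mathcal N$.
\end{itemize}
Subdivide $\Gamma$ into a simplicial graph, so finely that $p$ varies by less than $1/4$ on any
product of two edges. After a small perturbation, $p$ is rational on pairs of vertices. Let
$\mathcal V$ be the set of vertices. Call two vertices \emph{near} if they are equal or adjacent,
and \emph{far} otherwise.

\begin{prop}
\label{prop:graph}
Let $r=\pm1$. There is no family of functions $b_{v_1,v_3}\colon\mathcal V^2\to R$, indexed by
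near pairs $(v_1,v_3)$, with the following properties.
\begin{enumerate}
\item Each $b_{v_1,v_3}$ has total weight $1$.
\item If $b_{v_1,v_3}(v_0,v_2)\neq0$, then $v_0$ and $v_2$ are near, and
$r\sum_jp(v_j,v_{j+1})\geq-1$.
\item The $v_0$--marginal does not depend on $v_1$, and the $v_2$--marginal does not depend on
$v_3$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that such a family exists. Let $\Omega\subset\Gamma\times\Gamma$ be the set where
$rp\geq-1$. If $b_{v_1,v_3}(v_0,v_2)\neq0$, then $rp\geq-1/4$ at some corner of the rectangle
$[v_0,v_2]\times[v_1,v_3]$. So the whole rectangle lies in $\Omega$.

For a vertex $v$, let $m_v$ be the $v_0$--marginal of $b_{v,v}$. We regard it as a $0$--chain of
total weight $1$ in $\Omega\cap(\Gamma\times\{v\})$. For an edge $[v,v']$, we claim that
\begin{equation}
\label{eq:transport}
m_v\text{ and }m_{v'}\text{ are homologous in }\Omega\cap(\Gamma\times[v,v']).
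\end{equation}
By (3), $m_v$ is also the $v_0$--marginal of $b_{v',v}$. The rectangles show that it is homologous
to the $v_2$--marginal of $b_{v',v}$, placed over $v'$. By (3) again, this is the $v_2$--marginal of
$b_{v',v'}$, which is homologous to $m_{v'}$. This proves the claim.

Suppose $r=1$. The part of $\Omega$ over $\Gamma_1$ lies in $\mathcal N$. Pull it back along the
path $[0,1]\to\Gamma_1$ that goes once around the circle. On the pullback, $\theta(u,t)-t$ is a
locally constant function with values in $\ZZ/2\ZZ$. By \eqref{eq:transport}, the weight of $m_0$
on $\{\theta=0\}$ equals its weight on $\{\theta=1\}$. These two weights add up to $1$, which is
impossible in $R$.

Suppose $r=-1$. The part of $\Omega$ over $\Gamma_2$ lies in $\Gamma_1\times\Gamma_2$, and misses
the transpose of $Z$. So $m_*$ is supported on the five open arcs $(\frac i5,\frac{i+1}5)$ of
$\Gamma_1$. Let $w_i$ be its weight on the $i$--th arc, for $i\in\ZZ/5$. Along the first circle the
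five cut points rotate by $2/5$. So \eqref{eq:transport} gives $w_i=w_{i+2}$, and hence $w_i=1/5$
for all $i$. Along the second circle the arc $(0,\frac25)$ is carried to the arc $(0,\frac45)$. So
$w_0+w_1=w_0+w_1+w_2+w_3$, which is false.
\end{proof}

\subsection{Encoding by a quadratic form}
\label{sec:encoding}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $n=|\mathcal V|+1$. We write a vector of $\ZZ^n$ as $(r,(u_v)_{v\in\mathcal V})$, and put
\[
\pi_v=\tfrac12(u_v+r),\qquad h=\Bigl(r-\sum_v\pi_v\Bigr)^2 .
\]
For $r=\pm1$ and $v\in\mathcal V$, the \emph{word} $\langle r,v\rangle$ is the sign vector with
first entry $r$, with $u_v=r$, and with all other entries equal to $-r$. On this word $\pi_v=r$,
and the other $\pi_{v'}$ vanish. The function $h$ vanishes on words, and is at least $1$ on every
other sign vector.

Let $r_j$ be the first entry of $\eps_j$. Define a rational quadratic form
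$f=\sum_j(-1)^jf_j$ on $\Lambda$ by
\begin{align*}
f_j={}&\sum_{v,v'}p(v,v')\,\pi_v(\eps_j)\,\pi_{v'}(\eps_{j+1})
+c_1\sum_{v,v'\text{ far}}\pi_v(\eps_j)\,\pi_{v'}(\eps_{j+2})\\
&-c_2(r_j+r_{j+2})^2-c_3\,h(\eps_j)-c_4|\eps_j|^2 .
\end{align*}
Here $c_1,c_2,c_3,c_4$ are positive integers, each chosen large compared with the earlier ones.
Clearly $f\circ\sigma=-f$, and $f$ is negative definite on $\Lambda_A$. Choose a positive integer
$c\geq4k$ such that the Gram matrix of $cf$ is integral and divisible by $8$. Let $Q$ be the sum of
this matrix and $D$. Then $Q$ is polarized and anti-invariant, and $Q\equiv D$ modulo $8$.

Suppose that $a$ is a strategy of level $-k$. We only look at the moves
\[
\eps_1=\langle1,v_1\rangle,\qquad\eps_3=\langle-1,v_3\rangle ,
\]
where $v_1$ and $v_3$ are arbitrary vertices. Let $x$ have nonzero weight for such a move. Since
$x$ is odd and $y$ is a sign vector, $D(\eps,\eps)\leq0$. So (S2) gives $f(x,y)\geq-1$.

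We now use the constants in decreasing order. The choice of $c_4$ forces $x$ to be a sign vector.
The choice of $c_3$ then forces $\eps_0$ and $\eps_2$ to be words. The choice of $c_2$ forces
$r_2=-r_0$. So $\eps_0=\langle r,v_0\rangle$ and $\eps_2=\langle-r,v_2\rangle$ for some $r=\pm1$.
For these vectors $(-1)^jr_jr_{j+1}=r$ for all $j$, and therefore
\[
f(x,y)=r\sum_jp(v_j,v_{j+1})-2c_1[v_0,v_2\text{ far}]+2c_1[v_1,v_3\text{ far}].
\]
A bracket is $1$ if its condition holds, and $0$ otherwise. If $v_1$ and $v_3$ are near, then the
choice of $c_1$ forces $v_0$ and $v_2$ to be near, and $r\sum_jp(v_j,v_{j+1})\geq-1$.

Let $w_r$ be the total weight of the vectors $x$ with a given value of $r$. It can be read off from
the $\eps_0$--marginal, so it does not depend on $v_1$. It can also be read off from the
$\eps_2$--marginal, so it does not depend on $v_3$. Since $w_1+w_{-1}=1$ and $R$ is a local ring,
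one of the two constants $w_r$ is a unit. Keep only the weights with this value of $r$, and divide
them by $w_r$. The result contradicts Proposition~\ref{prop:graph}.
\end{proof}

\section{From Floer homology to strategies}
\label{sec:strategies}

Let $Q$ be a polarized anti-invariant integer form on $(\ZZ^n)^4$ with $Q\equiv I$ modulo $2$. By
Lemma~\ref{lem:realization}, it is the linking matrix of a symmetric link $L\subset S^3$. Let $N$ be
the surgery on $L^{[g]}$. As $\det Q$ is odd, $N$ has a unique spin structure $\ttt$.

\begin{thm}
\label{thm:strategy}
Fix $k\geq0$. If $g$ is sufficiently large and $d_R(N,\ttt)\geq-k$, then $Q$ has a strategy of level
$-k$.
\end{thm}

\begin{proof}
We write $L$ for $L^{[g]}$. The proof applies Proposition~\ref{prop:high}(b) finitely many times,
each time with a bound $d$ that depends only on $Q$ and $k$. We take $g$ large enough for all of
these applications.

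Let $X$ and $X_A$ be the 4--manifolds obtained from $B^4$ by attaching handles along $L$ and $L_A$.
Put $N_A=\partial X_A$, and let $V\colon N\to N_A$ be the cobordism~\eqref{eq:V}. For an odd vector
$\eps=(x,y)\in H_2(X)$, let $\sss_{x,y}$ be the $\Spinc$ structure on $X$ with $c_1=\PD[\eps]$. It
restricts to $\ttt$ on $N$. Its restriction $\vvv_y$ to $V$ depends only on $y$. As $x$ varies, its
restrictions to $X_A$ run once through all the extensions of $\vvv_y|_{N_A}$.

Let $\psi_{x,y}\in H(N_A)$ be the image of the generator of $H(S^3)$ under the map of
$(X_A,\sss_{x,y})$. We choose the signs so that $\tau(\psi_{x,y})=1$. The manifolds $X_A$ and $V$
both have $b_2=2n$, and $V$ carries the orientation opposite to that of $X$. Hence
\begin{equation}
\label{eq:payoff}
\deg\psi_{x,y}-\deg\vvv_y=\tfrac14c_1(\sss_{x,y})^2=q(x,y).
\end{equation}

\smallskip
\emph{Step 1: the weights.}
Let $\xi\in H(N,\ttt)$ be homogeneous of degree $e\geq-k$, with $\tau(\xi)=1$. For a sign vector
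$y$, put $\xi_y=F_{V,\vvv_y}(\xi)$.

By Lemma~\ref{lem:delta}, a nonempty sublink of $L_A$ has $\delta=-g(n_0+n_2)+O(1)$. So
Proposition~\ref{prop:high}(b) applies with $J^g=S=L_A$. It gives an expression
\begin{equation}
\label{eq:expansion}
\xi_y=\sum_xa_y(x)\,U^{(q(x,y)-e)/2}\,\psi_{x,y},\qquad a_y(x)\in R.
\end{equation}
The exponents come from \eqref{eq:payoff}, and only terms with nonnegative integer exponents occur.
This proves (S2). Applying $\tau$ proves (S1).

For (S3), let $y$ and $y'$ be sign vectors that differ only at one component $K$ of $L_1$, where
$y$ is $-1$ and $y'$ is $+1$. We will show that $a_y$ and $a_{y'}$ have the same
$\eps_0$--marginal.

\smallskip
\emph{Step 2: comparing two moves.}
Let $J$ be the link $L_A\cup K$, where $K$ is given a new framing. We choose it independent of $g$,
and so negative that the linking matrix of $J$ is negative definite. Let $X_J$ be the corresponding
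4--manifold, and write $X_J=X_A\cup W$, where $W\colon N_A\to\partial X_J$ is the trace of $K$. Let
$[K]$ denote the homology class of the handle on $K$, in $X$ or in $X_J$.

The cores of the old and the new handle on $K$ form a sphere $\Sigma\subset V\cup W$ of negative
square. Orient it so that $\PD[\Sigma]$ restricts to $\PD[K]$ on $W$. On $V$ it then restricts to
$\vvv_{y'}-\vvv_y$. Adding the dual of the cocore of $W$ to a $\Spinc$ structure changes its value
on $\Sigma$ by $\pm2$, and does not change it on $V$. So $\vvv_y|_{N_A}$ has an extension $\www$
over $W$ with
\[
\langle c_1(\vvv_y\cup\www),\Sigma\rangle=-\Sigma^2 .
\]
Put $\www'=\www+\PD[K]$. Then $\vvv_{y'}\cup\www'=(\vvv_y\cup\www)+\PD[\Sigma]$, and the sphere
relation of Section~\ref{sec:cobordisms} gives
\begin{equation}
\label{eq:edge}
F_{W,\www}(\xi_y)=F_{W,\www'}(\xi_{y'}).
\end{equation}
Substitute \eqref{eq:expansion} in both sides. The terms are multiples of the relative invariants of
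$X_J$ in the $\Spinc$ structures $\sss_{x,y}\cup\www$ and $\sss_{x',y'}\cup\www'$, where $\sss$ is
restricted to $X_A$. These structures differ by
\begin{equation}
\label{eq:difference}
(\sss_{x',y'}\cup\www')-(\sss_{x,y}\cup\www)=\PD\bigl[\tfrac12(x'-x)+[K]\bigr].
\end{equation}

\smallskip
\emph{Step 3: separating the terms.}
Now attach the handles of $X_J$ in a different order. Attach $L_2\cup K$ first, to get a 4--manifold
$X'$, and then attach $L_0$, to get a cobordism $W_0\colon\partial X'\to\partial X_J$.

Consider a sublink of $J$ with $n_0\geq1$. By Lemma~\ref{lem:delta}, it has
$\delta=-g(n_0+n_2)+O(1)$ if it does not contain $K$. If it contains $K$, then
\[
\delta=-g\bigl(2n_0-(1+n_2)+n_2\bigr)+O(1)=-g(2n_0-1)+O(1).
\]
Both tend to $-\infty$. So Proposition~\ref{prop:high}(b) applies with $S=L_0$, and $\Phi_{W_0}$ is
injective in the degree of \eqref{eq:edge}.

Every term in \eqref{eq:edge} is the image under $\Phi_{W_0}$ of a multiple of a relative invariant
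of $X'$. It comes from the summand indexed by the restriction of its $\Spinc$ structure to $W_0$.
For $u\in H_2(X_J)$, the class $\PD[u]$ vanishes on $W_0$ exactly when $u\in H_2(X')$, that is, when
$u$ has no $L_0$ part. By \eqref{eq:difference}, and the same formula without $[K]$ for two terms
on the same side, two terms come from the same summand exactly when they have the same $\eps_0$.

By injectivity, the two sides agree in each summand. Applying $\tau$ in the summand of a given
$\eps_0$, we get
\[
\sum_{\eps_2}a_y(\eps_0,\eps_2)=\sum_{\eps_2}a_{y'}(\eps_0,\eps_2).
\]
Any two choices of $\eps_1$ are related by changing one sign at a time. So the $\eps_0$--marginal
does not depend on $\eps_1$. The same argument, with all indices shifted by $2$, shows that the
$\eps_2$--marginal does not depend on $\eps_3$.
\end{proof}

\section{Integer homology spheres}
\label{sec:spheres}

Theorems~\ref{thm:game} and~\ref{thm:strategy} give symmetric manifolds on which $d_R$ is very
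negative in the spin structure. It remains to remove their homology.

\subsection{Surgeries that preserve the bound}
\label{sec:preserve}

\begin{prop}
\label{prop:step}
Let $(N,\sigma)$ be symmetric, and let $\ttt$ be a $\sigma$--invariant spin structure with
$d_R(N,\ttt)<-k$. There is a constant $C$ with the following property. Let $L\subset N$ be a
polarized symmetric link, with linking form $Q$, such that
\begin{enumerate}
\item $\ttt$ extends to a spin structure on the trace of $L$;
\item $Q(u,u)<-C$ for all nonzero $u\in\Lambda_A$.
\end{enumerate}
Then, for large $g$, the induced spin structure $\ttt'$ on $N'=N_{L^g}$ is $\sigma$--invariant and
satisfies $d_R(N',\ttt')<-k$.
\end{prop}
\begin{proof}
The extension of $\ttt$ over the trace is unique, so $\ttt'$ is invariant. Choose $C>0$ with
$d_R(N,\uuu)-C<-k$ for all $\Spinc$ structures $\uuu$ on $N$.

Let $K_1,\dots,K_m$ be the components of $L_A$. We attach handles along the knots $K_i\#T_{g_i}$,
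one at a time. Each has negative self-linking in the manifold produced by the earlier ones. By
Proposition~\ref{prop:high}(a), we can choose $g_1,\dots,g_m$ in turn so that the map $\Phi$ of each
handle is surjective in degrees $\geq-k$. Let $W\colon N\to N''$ be the union of these handles. The
map of a single negative definite handle has degree at most $1/4$. So $\Phi_W$ is surjective in
degrees $\geq-k+m/4$.

Take $g\geq\max g_i$. The cobordism $V$ of \eqref{eq:V} leads from $N'$ to the surgery on $L_A^g$,
and its spin structure has degree $m/4$. We continue from there to $N''$ by changing positive
crossings of the torus knots to negative ones, until the summand on $K_i$ is $T_{g_i}$. Each change
is a $(-1)$--framed handle on a null-homologous unknot, which has a $\Spinc$ structure of degree
$0$. So we have a definite cobordism of degree $m/4$ from $(N',\ttt')$ to $(N'',\ttt'')$. Here
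$\ttt''$ is the restriction of the spin structure $\sss_0$ on $W$ that extends $\ttt$.

Suppose $d_R(N',\ttt')\geq-k$. Then there is a homogeneous $\xi\in H(N'',\ttt'')$, of degree at
least $-k+m/4$, such that $\tau(\xi)$ is a unit. The $\Spinc$ structures on $W$ that restrict to
$\ttt''$ are $\sss_u=\sss_0+\PD[u]$ for $u\in\Lambda_A$, and $\deg\sss_u=Q(u,u)+m/4$. By
surjectivity,
\[
\xi=\sum_uF_{W,\sss_u}(\xi_u)
\]
for some homogeneous classes $\xi_u\in H(N,\sss_u|_N)$. Since $R$ is local, some $\tau(\xi_u)$ is a
unit. For this $u$ we have $d_R(N,\sss_u|_N)+Q(u,u)\geq-k$. For $u=0$ this contradicts the
hypothesis on $\ttt$, and for $u\neq0$ it contradicts the choice of $C$.
\end{proof}

\subsection{Splitting the homology}
\label{sec:split}

\begin{prop}
\label{prop:split}
For every $k\geq0$ there is a symmetric manifold $(N,\sigma)$, with an invariant spin structure
$\ttt$, such that $d_R(N,\ttt)<-k$ and
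\[
H_1(N)=G\oplus\sigma G\oplus\sigma^2G\oplus\sigma^3G
\]
for some subgroup $G$. The sum is orthogonal for the linking form.
\end{prop}
\begin{proof}
Let $Q$ be given by Theorem~\ref{thm:game}. By Theorem~\ref{thm:strategy}, there is a symmetric link
$L\subset S^3$ with linking matrix $Q$ whose surgery $N_1$ has $d_R(N_1,\ttt_1)<-k$. Here $\ttt_1$ is
the unique spin structure. It corresponds to the characteristic sublink consisting of all of $L$.

Choose a large $b$ with $2^b\equiv1$ modulo $\det Q$, and put $Q'=(1-2^b)Q^{-1}$. This is an
anti-invariant integer matrix, and $Q'\equiv I$ modulo $2$. Take a $\sigma$--invariant set of
meridians, one for each component of $L$. Modify them as in the proof of
Lemma~\ref{lem:realization}, to obtain an invariant framed link $L'$ such that $L\cup L'$ has
linking matrix
\[
\begin{pmatrix}Q&I\\I&Q'\end{pmatrix},\qquad\text{with inverse}\qquad
-2^{-b}\begin{pmatrix}Q'&-I\\-I&Q\end{pmatrix}.
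\]

The linking form of $L'$ in $N_1$ is $Q'-Q^{-1}=-2^bQ^{-1}$. As $Q$ is polarized, $Q^{-1}$ is
positive definite on the odd sectors. So $L'$ is a polarized symmetric link in $N_1$, once we
renumber its sectors and reverse the orientations in two of them. It satisfies condition (2) of
Proposition~\ref{prop:step} when $b$ is large. Since $Q'$ has odd diagonal entries, $L$ is still a
characteristic sublink of $L\cup L'$. So condition (1) holds as well. Let $(N,\ttt)$ be the manifold
that the proposition provides.

Eliminating the meridians of $L$ from the presentation of $H_1(N)$ leaves the relation matrix
$I-QQ'=2^bI$. So $H_1(N)=\Lambda/2^b\Lambda$, with $\sigma$ acting by the shift. By the formula for
the inverse, the linking form is $\pm2^{-b}Q$.

Write $D^{-1}Q=1+8E$, where $E$ is an integer matrix. It commutes with $\sigma$ and is self-adjoint
for $D$. The binomial series
\[
\rho=(1+8E)^{-1/2}=\sum_{i\geq0}\binom{2i}{i}(-2E)^i
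\]
converges over the 2--adic integers. It defines an automorphism that commutes with $\sigma$ and
satisfies $Q(\rho u,\rho v)=D(u,v)$. The sectors are orthogonal for $D$, so we can take $G$ to be the
image of $\rho\Lambda_0$ in $\Lambda/2^b\Lambda$.
\end{proof}

\subsection{Proofs}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$, $\ttt$, and $G$ be as in Proposition~\ref{prop:split}, and let $C$ be the constant of
Proposition~\ref{prop:step}. The spin structure defines a quadratic refinement
$\phi\colon H_1(N)\to\QQ/\ZZ$ of the linking form. It is characterized as follows: $\ttt$ extends
over the trace of a framed knot $K$ exactly when half the self-linking of $K$ is $\phi[K]$ modulo
$\ZZ$.

By Lemma~\ref{lem:lattice}, there is an even positive definite lattice $P$ with discriminant form
$(G,-\phi)$, all of whose nonzero dual vectors have norm greater than $C$. Put $\Lambda_0=P^*$, with
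the negative of its form. Extend this to an anti-invariant form $Q$ on $\Lambda=\bigoplus\Lambda_j$
by making the sectors orthogonal. Map a basis of $\Lambda_0$ to $H_1(N)$ by the projection
$P^*\to P^*/P=G$. The groups $\sigma^jG$ are orthogonal, so $Q$ agrees modulo $\ZZ$ with the linking
form of $N$. By Lemma~\ref{lem:realization}, it is realized by a symmetric link $L\subset N$.

This link is polarized and satisfies condition (2) of Proposition~\ref{prop:step}. The spin
structure extends over the handles of $L_0$ by the choice of $P$, and over the other handles by
symmetry. So $Y=N_{L^g}$ has $d_R(Y)<-k$ for large $g$. By \eqref{eq:order},
\[
|H_1(Y)|=|G|^4\cdot(\det P^*)^4=1 .
\]
Thus $Y$ is an integer homology sphere, and $\sigma$ is an orientation-reversing diffeomorphism of
$Y$ of order four.

The manifold $Y\#Y\cong Y\#-Y$ bounds the homology ball $(Y\setminus B^3)\times[0,1]$. By
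Proposition~\ref{prop:invariance}, $Y$ bounds no rational homology ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The manifolds of Theorem~\ref{thm:main} generate a subgroup of $\Theta^3_\ZZ$ that is a vector space
over $\FF$. They have infinitely many different values of $d_R$. By
Proposition~\ref{prop:invariance}, the image of this subgroup in the rational homology cobordism
group is infinite. Any complement of the kernel has the required properties.
\end{proof}

\appendix
\section{Lattices with long dual vectors}
\label{sec:lattices}

The \emph{discriminant form} of an even lattice $P$ is the group $P^*/P$, with the quadratic
function $\frac12\,u\cdot u\in\QQ/\ZZ$. The \emph{norm} of $u$ is $u\cdot u$. We write $\min P$ for
the smallest norm of a nonzero vector of a positive definite lattice.

We use two classical results. First, every nondegenerate finite quadratic form is the discriminant
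form of an even positive definite lattice~\cite[Corollary~1.10.2]{Ni}. Second, by a theorem of
Conway and Thompson~\cite[Chapter~II, \S9]{MH}, there are positive definite unimodular lattices of
every rank whose minima tend to infinity with the rank. In ranks divisible by $8$ they can be taken
to be even, since an odd unimodular lattice $E$ of such a rank has an even unimodular neighbor
inside $\frac12E$. The following lemma combines these results by a version of Kneser's neighbor
construction.

\begin{lem}
\label{lem:lattice}
Given a nondegenerate finite quadratic form and a number $C$, there is an even positive definite
lattice $P$ with that discriminant form and with $\min P^*>C$.
\end{lem}
\begin{proof}
Let $P_0$ be any even positive definite lattice with the given discriminant form, and let $n\geq1$
be its rank. Choose an odd prime $\ell$ that does not divide $\det P_0$, with
$\ell^2\min P_0^*>C$. Then choose an even unimodular positive definite lattice $E$, of rank greater
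than $n$, with $\min E>\ell^2C$.

Over the $\ell$--adic integers, a unimodular lattice contains every unimodular lattice of smaller
rank. So there is a homomorphism $\psi\colon P_0\to E$ with
\[
\psi u\cdot\psi u'\equiv-u\cdot u'\pmod{\ell^2}.
\]
It is injective modulo $\ell$. Let $I\subset P_0\oplus E$ be its graph, and put
\[
P'=\{z\in P_0\oplus E: z\cdot I\subset\ell\ZZ\},\qquad P=P'+\ell^{-1}I .
\]
Then $P$ is an even lattice. The lattice $P'$ has index $\ell^n$ both in $P$ and in $P_0\oplus E$.
So $P$ is unimodular at $\ell$, and agrees with $P_0\oplus E$ at all other primes. It follows that
$P$ has the same discriminant form as $P_0$, and that $P^*\subset\ell^{-1}(P_0^*\oplus E)$.

A vector of $P^*$ with nonzero $E$ component has norm at least $\ell^{-2}\min E>C$. Now consider a
nonzero vector $(w,0)\in P^*$. Locally at $\ell$, we can write it as $z+\ell^{-1}(u,\psi u)$ with
$z\in P'$. Then $\psi u\equiv0$ modulo $\ell$, so $u\equiv0$ modulo $\ell$. Hence $(w,0)$ lies in
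$P'$ locally at $\ell$, which means that $w$ pairs to zero modulo $\ell$ with all of $P_0$.
Therefore $w\in\ell P_0^*$, and its norm is at least $\ell^2\min P_0^*>C$.
\end{proof}

\begin{thebibliography}{DHST}

\bibitem[AM]{AM} M.~Abouzaid and C.~Manolescu, \emph{Canonical orientations in Heegaard Floer
theory}, preprint (2025).

\bibitem[BL]{BL} J.~A. Baldwin and A.~S. Levine, \emph{A combinatorial spanning tree model for knot
Floer homology}, Adv. Math. \textbf{231} (2012).

\bibitem[BC]{BC} K.~Boyle and W.~Chen, \emph{Negative amphichiral knots and the half-Conway
polynomial}, Rev. Mat. Iberoam. \textbf{40} (2024).

\bibitem[DHST]{DHST} I.~Dai, J.~Hom, M.~Stoffregen, and L.~Truong, \emph{An infinite-rank summand of
the homology cobordism group}, Duke Math. J. \textbf{172} (2023).

\bibitem[FS]{FS} R.~Fintushel and R.~J. Stern, \emph{Instanton homology of Seifert fibred homology
three spheres}, Proc. London Math. Soc. \textbf{61} (1990).

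\bibitem[Fr]{Fr} K.~A. Fr{\o}yshov, \emph{Equivariant aspects of Yang--Mills Floer theory}, Topology
\textbf{41} (2002).

\bibitem[Fu]{Fu} M.~Furuta, \emph{Homology cobordism group of homology 3--spheres}, Invent. Math.
\textbf{100} (1990).

\bibitem[Ga]{Ga} M.~Gartner, \emph{Projective naturality in Heegaard Floer homology}, Algebr. Geom.
Topol. \textbf{23} (2023).

\bibitem[HKL]{HKL} M.~Hedden, S.-G. Kim, and C.~Livingston, \emph{Topologically slice knots of
smooth concordance order two}, J. Differential Geom. \textbf{102} (2016).

\bibitem[HL]{HL} M.~Hedden and A.~S. Levine, \emph{A surgery formula for knot Floer homology},
Quantum Topol. \textbf{15} (2024).

\bibitem[HSZ]{HSZ} K.~Hendricks, M.~Stoffregen, and I.~Zemke, \emph{A note on the involutive
invariants of splices}, preprint.

\bibitem[JTZ]{JTZ} A.~Juh\'asz, D.~Thurston, and I.~Zemke, \emph{Naturality and mapping class groups
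in Heegaard Floer homology}, Mem. Amer. Math. Soc. \textbf{273} (2021).

\bibitem[Ma1]{Ma1} C.~Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer homology and the
triangulation conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Ma2]{Ma2} C.~Manolescu, \emph{Homology cobordism and triangulations}, Proceedings of the
International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[MO]{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries
on links}, arXiv:1011.1317.

\bibitem[MH]{MH} J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[Ni]{Ni} V.~V. Nikulin, \emph{Integral symmetric bilinear forms and some of their
applications}, Math. USSR Izv. \textbf{14} (1980).

\bibitem[OS1]{OS:graded} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and
intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

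\bibitem[OS2]{OS:alternating} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Heegaard Floer homology and
alternating knots}, Geom. Topol. \textbf{7} (2003).

\bibitem[OS3]{OS:symplectic} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangle invariants and
the topology of symplectic four-manifolds}, Duke Math. J. \textbf{121} (2004).

\bibitem[OS4]{OS:triangles} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangles and invariants
for smooth four-manifolds}, Adv. Math. \textbf{202} (2006).

\bibitem[OS5]{OS:links} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and
the multi-variable Alexander polynomial}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[OS6]{OS:rational} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and rational
surgeries}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem[PR]{PR} S.~Popescu and D.~Rohrlich, \emph{Quantum nonlocality as an axiom}, Found. Phys.
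\textbf{24} (1994).

\bibitem[Sa]{Sa} O.~\c{S}avk, \emph{A survey of the homology cobordism group}, Bull. Amer. Math.
Soc. \textbf{61} (2024).

\bibitem[We]{We} Q.~Wei, \emph{Subtleties of the minmax selector}, Enseign. Math. \textbf{59}
(2013).

\bibitem[Za]{Za} R.~Zarev, \emph{Joining and gluing sutured Floer homology}, arXiv:1010.3496.

\end{thebibliography}

\end{document}
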